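\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\let\phi=\varphi
\let\e=\varepsilon

\newtheorem{thm}{Theorem}[section]
\newtheorem{definition}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{remark}[thm]{Remark}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\begin{document}

\title{Ergodic surfaces with eigenfunctions of maximal growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On every closed surface we construct a smooth metric whose geodesic flow is Bernoulli and whose Laplace eigenfunctions attain H\"ormander's sup-norm bound. The metrics come from a surface of revolution, modified so that almost all geodesics are scattered while a sector of meridians survives. In particular, the bound is attained in every genus, which answers a question of Sogge and Zelditch.
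\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

Let $(M,g)$ be a closed connected Riemannian surface, and let $(\phi_j)$ be an orthonormal basis of $L^2(M)$ with $-\Delta\phi_j=\lambda_j^2\phi_j$, $\lambda_j\ge0$. By the local Weyl law \cite{Ho} there is a constant $C$ such that
\begin{equation}\label{E1.1}
\sum_{\lambda\le\lambda_j\le\lambda+1}|\phi_j(x)|^2\le C(1+\lambda)\quad\text{for all }x\in M,\ \lambda\ge 0 .
\end{equation}
In particular $\|\phi_j\|_\infty=O(\lambda_j^{1/2})$. The following terminology is due to Sogge and Zelditch \cite{SZ1}.

\begin{definition}
The surface $(M,g)$ has maximal eigenfunction growth if, for some such basis, $\limsup_{j\to\infty}\lambda_j^{-1/2}\|\phi_j\|_\infty>0$.
\end{definition}

The classical examples are the spheres of revolution. Sogge and Zelditch asked whether there is any example of positive genus \cite[Section 1]{SZ1}, and Zelditch asked whether maximal growth forces the geodesic flow to be integrable \cite{Ze3}. For chaotic geodesic flows one expects small eigenfunctions: the random wave model predicts sup norms of order $\sqrt{\log\lambda_j}$, see \cite{Ze2}. The weakest form of this expectation is the subject of the present paper.

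\begin{question}\label{Q}
Does ergodicity of the geodesic flow exclude maximal eigenfunction growth?
\end{question}

\noindent Ergodic properties always refer to the Liouville measure. For real analytic surfaces the answer is yes, by a theorem of Sogge, Toth and Zelditch \cite{STZ}. We show that for smooth surfaces it is no, whatever the topology, and even for Bernoulli flows.

\begin{thm}\label{T1}
Every closed connected surface carries a $C^\infty$-metric with Bernoulli geodesic flow and maximal eigenfunction growth.
\end{thm}

The proof gives more. There are a point $x_0$ and a constant $c_0>0$ such that every orthonormal basis of eigenfunctions satisfies
\begin{equation}\label{E1.2}
\limsup_{\Lambda\to\infty}\ \frac1\Lambda\,\#\bigl\{j\;|\;\lambda_j\le\Lambda,\ |\phi_j(x_0)|\ge c_0\lambda_j^{1/2}\bigr\}>0 .
\end{equation}
By \eqref{E1.1} the cardinality in \eqref{E1.2} is $O(\Lambda)$ on every surface. So the large eigenfunctions are also as numerous as possible, in order of magnitude, along a sequence of $\Lambda$.

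We start from the following sphere of revolution $\Sigma$. Choose a smooth concave function $u\colon[0,\infty)\to[0,\frac\pi2]$ with
\begin{equation}\label{E1.3}
u(r)=r\text{ near }0,\qquad u'>0\text{ on }[0,2),\qquad u=\tfrac\pi2\text{ on }[2,\infty),
\end{equation}
and put $f(r)=\sin u(\min\{r,10-r\})$. In polar coordinates $(r,\theta)\in(0,10)\times S^1$, $S^1=\R/2\pi\Z$, we consider for $\e\ge0$ the metrics
\begin{equation}\label{E1.4}
\bar g_\e=dr^2+f_\e(r)^2d\theta^2,\qquad\text{where }f_\e^{-2}=f^{-2}+\e .
\end{equation}
The dual metric is $\bar g_\e^*(\xi)=\bar g_0^*(\xi)+\e\,\xi(\partial_\theta)^2$, so $\bar g_\e$ is smooth at the poles. The sphere $(\Sigma,\bar g_\e)$ consists of the flat cylinder $\{2\le r\le8\}$ and the two \emph{caps} $\{r\le2\}$ and $\{r\ge8\}$.

Our surfaces are double covers of $\Sigma$, branched at points of the cylinder, with the lifted metrics perturbed near the ramification points. Sections \ref{sec2}--\ref{sec4} contain the proof of

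\begin{proposition}\label{P1}
For every $\gamma\ge0$ the closed orientable surface $M$ of genus $\gamma$ admits a fixed point free, orientation reversing involution $\sigma$ and a smooth family of $\sigma$-invariant metrics $g_\e$, $\e\in[0,\e_0]$, $\e_0>0$, such that the following holds both on $M$ and on $M/\sigma$:
\begin{itemize}
\item[(i)] For every $\e$ the geodesic flow of $g_\e$ is Bernoulli.
\item[(ii)] For Lebesgue almost every $\e$ the metric $g_\e$ has property \eqref{E1.2}.
\end{itemize}
\end{proposition}

\noindent Since $M/\sigma$ is nonorientable with Euler characteristic $1-\gamma$, this implies Theorem \ref{T1}.

The construction resembles that of Bangert and Suhr \cite{BS}, who build on Gluck and Singer \cite{GS}. They perturb a surface of revolution so that selected meridians survive while others are scattered, and they follow the remaining geodesics by Clairaut's integral. Here a whole sector of meridians survives. It is a null set for the Liouville measure, but it carries approximate eigenfunctions that focus at the poles.

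Our metrics also share a principle with theirs \cite[Lemma A.2]{BS}: a metric may be changed at will orthogonally to a field of geodesics, without affecting these geodesics or their lengths. This is the role of $\e$ in \eqref{E1.4}. It moves the spectrum and leaves the frequencies of the sector fixed. The main new step is Proposition \ref{P4}, an estimate for the number of eigenvalues in bounded intervals, averaged over $\e$. It allows us to pass from approximate to true eigenfunctions. Sources are discussed in Section \ref{sec5}.

All geodesics have unit speed, and $C$ denotes constants that may change from line to line.

\section{The perturbed metrics $g_\e$}\label{sec2}

Fix $\gamma\ge0$. Choose distinct points $p_i=(5,\theta_i)\in\Sigma$, $1\le i\le2\gamma+2$, with $0<|\theta_i|<\frac\pi4$, such that the reflection $\theta\mapsto-\theta$ permutes them. Choose $\delta>0$ so small that the closed $\bar g_0$-discs of radius $\delta$ about the $p_i$ are disjoint and contained in
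\begin{equation}\label{E2.1}
\{4<r<6,\ 0<|\theta|<\tfrac\pi4\}.
\end{equation}

The conformal coordinate $z=\exp(\int_5^r\frac{dr}{f}+\sqrt{-1}\,\theta)$ identifies $(\Sigma,\bar g_0)$ with the Riemann sphere, and the reflection with $z\mapsto\bar z$. Let $M$ be the compact Riemann surface of
\[
t^2=-\prod_{i}\bigl(z-z(p_i)\bigr).
\]
It has genus $\gamma$, and $P(z,t)=z$ is a double cover $P\colon M\to\Sigma$ branched exactly over the $p_i$. We put $\sigma(z,t)=(\bar z,\bar t)$. The right hand side of the equation is negative for real $z$, and $t/z^{\gamma+1}=\pm\sqrt{-1}$ at the two points over $z=\infty$. Hence $\sigma$ has no fixed point.

We regard $r$ and $\theta$ as functions on $M$ as well, and $\partial_\theta$ as a vector field away from the ramification points. Let $D_i\subset M$ be the preimage of the open disc of radius $\delta$ about $p_i$. It is again a disc. We set
\[
D=\bigcup_iD_i,\qquad Z=\{x\in M\;|\;3<r(x)<4\}.
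\]
The cover is trivial over $\{r<4\}$ and over $\{r>6\}$. So $M$ contains four caps, and $Z$ consists of two copies of $(3,4)\times S^1$.

\begin{proposition}\label{P2}
There exist $\e_0\in(0,1]$, a smooth metric $g_0$ on $M$, and a smooth field $q$ of nonnegative quadratic forms on $T^*M$ such that the metrics $g_\e$ defined by
\begin{equation}\label{E2.2}
g_\e^*=g_0^*+\e q,\qquad\e\in[0,\e_0],
\end{equation}
are $\sigma$-invariant and have the following properties:
\begin{itemize}
\item[(i)] On $M\setminus D$ we have $g_\e=P^*\bar g_\e$ and $q(\xi)=\xi(\partial_\theta)^2$.
\item[(ii)] The curvature of $g_\e$ is negative at every point of $D$.
\item[(iii)] If $c\colon\R\to M$ is a $g_\e$-geodesic and $q$ vanishes on $g_\e(\dot c(s),\cdot)$ for all $s\in\R$, then $c$ meets $Z$.
\end{itemize}
\end{proposition}

The proof is a local computation, which is carried out in the appendix.

\begin{remark}
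The set $\{\frac\pi4\le|\theta|\le\frac{3\pi}4\}$ is invariant under $\theta\mapsto\theta+\pi$. By \eqref{E2.1} and (i), the meridians in this set lift to closed $g_\e$-geodesics of length $20$, for every $\e$. They form the sector mentioned in the introduction.
\end{remark}

\section{Ergodicity of the $g_\e$-geodesic flow}\label{sec3}

This section contains the proof of Proposition \ref{P1}(i). We fix $\e\in[0,\e_0]$ and identify normal Jacobi fields along a geodesic with solutions of $J''+KJ=0$.

We use the following special case of the criterion of Katok and Burns for contact flows \cite[Section 4]{KB}. In their terminology the infinitesimal Lyapunov function is $\operatorname{sign}(JJ')|JJ'|^{1/2}$. For the ergodicity statement see also \cite{BG1}.

\begin{thm}[Katok--Burns]\label{TKB}
Let $\Phi^s$ be the geodesic flow of a closed smooth Riemannian surface, and let $U$ be an open subset of the unit tangent bundle. Assume:
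\begin{itemize}
\item[(a)] If $s>0$ and $v,\Phi^s(v)\in U$, then every nonzero normal Jacobi field along the geodesic of $v$ satisfies $(JJ')(s)>(JJ')(0)$.
\item[(b)] The set $\bigcup_{s\in\R}\Phi^s(U)$ is connected and has full measure.
\end{itemize}
Then $\Phi^s$ is ergodic and Bernoulli.
\end{thm}

We first describe the geodesics of $(\Sigma,\bar g_\e)$. Clairaut's integral $I=\bar g_\e(\dot c,\partial_\theta)$ satisfies $|I|\le I_\e:=(1+\e)^{-1/2}$, and $I_\e$ is the value of $f_\e$ on the cylinder. The geodesics with $I=0$ are the meridians. Those with $|I|=I_\e$ are the parallels of the cylinder.

Now let $0<|I|<I_\e$. Since $f_\e'>0$ on $(0,2)$, the function $r\circ c$ oscillates periodically between the two solutions of $f_\e(r)=|I|$. The geodesic crosses the boundaries of the caps transversally. During each passage through a cap, $\theta$ changes by an amount $\Theta(I)$, which is a smooth odd function of $I$.

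\begin{lemma}\label{L3.2}
We have $\Theta'(I)\ge0$ for $0<|I|<I_\e$.
\end{lemma}

\begin{proof}
We may assume $I>0$. The number $p=I(1-\e I^2)^{-1/2}\in(0,1)$ increases with $I$, and $1-I^2f_\e^{-2}=(1-\e I^2)(1-p^2f^{-2})$. With $r_-\in(0,2)$ defined by $f(r_-)=p$ we get
\[
\Theta(I)=2\int_{r_-}^2\frac{If_\e^{-2}\,dr}{\sqrt{1-I^2f_\e^{-2}}}
=2\int_{r_-}^2(1+\e f^2)\frac{p\,dr}{f\sqrt{f^2-p^2}} .
\]
Define $r=r(p,\alpha)$ for $\alpha\in(0,\frac\pi2)$ by $f(r)^{-2}=p^{-2}\cos^2\alpha+\sin^2\alpha$. Since $f'=u'\sqrt{1-f^2}$, we have
\[
d\alpha=\frac{p\,df}{f\sqrt{1-f^2}\sqrt{f^2-p^2}}=\frac{p\,u'\,dr}{f\sqrt{f^2-p^2}},
\]
and therefore
\[
\Theta(I)=2\int_0^{\pi/2}\frac{1+\e f^2}{u'}\bigl(r(p,\alpha)\bigr)\,d\alpha .
\]
Now $r(p,\alpha)$ increases with $p$, and $(1+\e f^2)/u'$ is nondecreasing on $(0,2)$ because $u$ is concave.
\end{proof}

\begin{lemma}\label{L3.3}
Let $c$ be a $g_\e$-geodesic with $c(0),c(s_1)\in D$, where $s_1>0$. Then $(JJ')(s_1)>(JJ')(0)$ for every nonzero normal Jacobi field $J$ along $c$.
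\end{lemma}

\begin{proof}
Outside the caps we have $(JJ')'=J'^2-KJ^2\ge0$, with strict inequality in $D$. The boundaries of the caps are geodesics disjoint from $D$. So $c|_{[0,s_1]}$ crosses them transversally and finitely often. It remains to show that $JJ'$ is not smaller at the end of a passage through a cap than at its beginning. By continuity we may assume that $I\neq0$ for this passage.

Realize $J$ by a variation through geodesics. At a crossing of the boundary let $\delta\theta$ and $\delta I$ be the derivatives of the crossing point and of Clairaut's integral with respect to the variation parameter. Write the velocity there as $\cos\alpha\,\partial_r+\sin\alpha\,I_\e^{-1}\partial_\theta$, so that $I=I_\e\sin\alpha$. The metric is flat on one side of the boundary. Hence, up to a common sign, $J=I_\e\cos\alpha\,\delta\theta$ and $J'=\delta\alpha$. It follows that
\[
JJ'=\delta\theta\,\delta I
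\]
both at the entry and at the exit. The passage preserves $\delta I$ and adds $\Theta'(I)\delta I$ to $\delta\theta$. So it adds $\Theta'(I)(\delta I)^2$ to $JJ'$, and this is nonnegative by Lemma \ref{L3.2}.
\end{proof}

\begin{lemma}\label{L3.4}
Almost every $g_\e$-geodesic meets $D$.
\end{lemma}

\begin{proof}
A geodesic that misses $D$ projects to a $\bar g_\e$-geodesic that misses $P(D)$. The level sets of $I$ are null sets. So it suffices to show that only countably many values of $I$ occur for such geodesics.

If $0<|I|<I_\e$, then consecutive crossings of the circle $\{r=5\}$ in the direction of increasing $r$ differ by the angle
\[
2\Theta(I)+\frac{12\,I}{I_\e\sqrt{I_\e^2-I^2}} .
\]
By Lemma \ref{L3.2} this angle is strictly increasing on $(-I_\e,0)$ and on $(0,I_\e)$. Thus it is an irrational multiple of $\pi$ for all but countably many $I$. In that case the crossings are dense in the circle, and some of them lie in $P(D)$.
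\end{proof}

\begin{proof}[Proof of Proposition \ref{P1}(i)]
Let $U$ be the set of unit vectors with footpoint in $D$. Lemma \ref{L3.3} is assumption (a) of Theorem \ref{TKB}. By Lemma \ref{L3.4} the union of the orbits through $U$ has full measure. For each $i$ the union of the orbits that pass over $D_i$ is connected. Any two of these unions intersect, since $D_i$ and $D_j$ are joined by a geodesic. This proves (b). The image of $U$ in the unit tangent bundle of $M/\sigma$ inherits (a) and (b).
\end{proof}

\section{Large $g_\e$-eigenfunctions}\label{sec4}

We turn to Proposition \ref{P1}(ii) and begin with an outline. Let $\Delta_\e$ be the Laplacian of $(M,g_\e)$. Let $N_\e(E,w)$ be the number of eigenvalues of $-\Delta_\e$ in $[E-w,E+w]$, counted with multiplicity. The surviving sector produces frequencies $\omega_k$, independent of $\e$, such that the eigenfunctions with eigenvalue at bounded distance from $\omega_k^2$ are jointly large at a pole, see Lemmas \ref{L4.5} and \ref{L4.6}. One of them is large if there are only boundedly many. For almost every $\e$ this happens for many $k$, because of the following estimate.

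\begin{proposition}\label{P4}
For every $w>0$ we have
\[
\limsup_{E\to\infty}\int_0^{\e_0}N_\e(E,w)\,d\e<\infty .
\]
\end{proposition}

The difficulty is that an eigenvalue may move very slowly with $\e$. We will see that the eigenfunctions which reach a given eigenvalue at different parameters are orthogonal for the form $Q$ that measures their speed. Bessel's inequality then shows that few of them are slow.

We first pass to operators that depend affinely on $\e$. Let $dA$ be the area measure of $g_0$. Until the end of the proof of Proposition \ref{P4}, the norm $\|\cdot\|$, the inner product and the divergence refer to $dA$. Put
\[
Q(v)=\int_M\bigl(q(dv)+|v|^2\bigr)dA,\qquad
A_\e=-\operatorname{div}\operatorname{grad}_{g_\e}+\,\e .
\]
We write $Q(\cdot,\cdot)$ for the associated positive definite Hermitian form. The operators $A_\e$ are elliptic and self-adjoint with domain $H^2(M)$. By \eqref{E2.2},
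\begin{equation}\label{E4.1}
\langle A_\e v,\tilde v\rangle=\langle A_0v,\tilde v\rangle+\e\,Q(v,\tilde v).
\end{equation}
If $\eta_\e^2\,dA$ is the area measure of $g_\e$, with $\eta_\e>0$, then
\begin{equation}\label{E4.2}
-\eta_\e\Delta_\e\eta_\e^{-1}=A_\e-\e+\eta_\e^{-1}\bigl(\operatorname{div}\operatorname{grad}_{g_\e}\eta_\e\bigr).
\end{equation}
So $-\Delta_\e$ is unitarily equivalent to the sum of $A_\e$ and a potential that is bounded uniformly in $\e$.

\begin{lemma}\label{L4.2}
There are constants $C$ and $\mu_0\ge50$ such that, if $\e\in[0,\e_0]$, $\mu\ge\mu_0$ and $A_\e v=\mu v$, then
\[
\|v\|^2\le C\Bigl(\int_Z|v|^2dA+\frac{Q(v)}{\mu}\Bigr).
\]
\end{lemma}

\begin{proof}
If not, there are $\e_n\to\e$, $\mu_n\to\infty$ and $v_n$ with $A_{\e_n}v_n=\mu_nv_n$ and
\begin{equation}\label{E4.3}
\|v_n\|=1,\qquad\int_Z|v_n|^2dA\to0,\qquad\mu_n^{-1}Q(v_n)\to0 .
\end{equation}
Put $h_n=\mu_n^{-1/2}$. After passing to a subsequence, $(v_n)$ has a semiclassical defect measure $\nu$, i.e.\ $\langle\operatorname{Op}_{h_n}(a)v_n,v_n\rangle\to\int a\,d\nu$ for all $a\in C_c^\infty(T^*M)$. We refer to \cite[Chapters 5 and 14]{Zw} for the calculus used here.

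The operators $h_n^2A_{\e_n}$ have principal symbols $g_0^*+\e_nq$, which converge to $g_\e^*$. By \eqref{E4.1} all remainder estimates are uniform in $n$. Ellipticity shows that $\nu$ is a probability measure on $\{g_\e^*=1\}$, and that the convergence extends to symbols that are polynomial on the fibres. Moreover,
\[
0=\frac{\sqrt{-1}}{h_n}\bigl\langle[h_n^2A_{\e_n},\operatorname{Op}_{h_n}(a)]v_n,v_n\bigr\rangle\to\int\{g_\e^*,a\}\,d\nu ,
\]
so $\nu$ is invariant under the geodesic flow of $g_\e$.

By \eqref{E4.3} we have $\nu(T^*Z)=0$ and $\int q\,d\nu=0$. Hence the support of $\nu$ contains a complete orbit which avoids $T^*Z$ and on which $q$ vanishes. This contradicts Proposition \ref{P2}(iii).
\end{proof}

From now on $i=\sqrt{-1}$ in exponents. For $y\in L^2([3,4])$ we write $\hat y(k)=\int_3^4y(r)e^{-ikr}dr$.

\begin{lemma}\label{L4.3}
Let $\kappa\ge5$, let $k$ be the integer part of $\kappa$, and let $y''=-\kappa^2y$ on $[3,4]$. Then
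\[
\int_3^4|y|^2dr\le8\bigl(|\hat y(k)|^2+|\hat y(-k)|^2\bigr).
\]
\end{lemma}

\begin{proof}
Write $y=a_+e^{i\kappa r}+a_-e^{-i\kappa r}$. Consider the matrix that maps $(a_+,a_-)$ to $(\hat y(k),\hat y(-k))$. Its diagonal entries have modulus at least $2\sin\frac12>0.9$, and its other entries have modulus at most $2/(\kappa+k)\le0.2$. So its inverse has norm less than $2$. Finally, $|y|^2\le2(|a_+|^2+|a_-|^2)$.
\end{proof}

\begin{lemma}\label{L4.4}
There is a constant $C$ with the following property. Let $\mu\ge\mu_0$, and let $v_1,\dots,v_n$ be $Q$-orthonormal functions such that $A_{\e_j}v_j=\mu v_j$ for some $\e_j\in[0,\e_0]$, $1\le j\le n$. Then
\[
\sum_{j=1}^n\|v_j\|^2\le C\Bigl(1+\frac n\mu\Bigr).
\]
\end{lemma}

\begin{proof}
By Lemma \ref{L4.2} it suffices to prove this bound for $\sum_j\int_{Z'}|v_j|^2dA$, where $Z'=(3,4)\times S^1$ is one of the two components of $Z$. On $Z'$ we have
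\[
dA=dr\,d\theta,\qquad q(dv)=|\partial_\theta v|^2,\qquad A_\e=-\partial_r^2-(1+\e)\partial_\theta^2+\e .
\]
For $v\in C^\infty(M)$ write $v|_{Z'}=(2\pi)^{-1/2}\sum_{m\in\Z}v^m(r)e^{im\theta}$. Since $q\ge0$ on all of $M$,
\begin{equation}\label{E4.4}
\sum_{m\in\Z}(1+m^2)\int_3^4|v^m|^2dr\le Q(v).
\end{equation}
Hence the modes with $1+m^2>\mu/4$ contribute at most $4n/\mu$ to the sum in question.

Now fix $m$ with $1+m^2\le\mu/4$. Then $(v_j^m)''=-\kappa_j^2v_j^m$, where $\kappa_j>0$ and
\[
\kappa_j^2=\mu-m^2-\e_j(1+m^2)\ge\frac\mu2\ge25 .
\]
The numbers $\kappa_j^2$ lie in an interval of length $1+m^2$. So the $\kappa_j$ lie in an interval of length at most $(1+m^2)/\sqrt\mu$, and their integer parts take at most $2+(1+m^2)/\sqrt\mu$ values.

By \eqref{E4.4} we have $|\widehat{v^m}(k)|^2\le Q(v)/(1+m^2)$ for all $v$ and $k$. Bessel's inequality for the linear functional $v\mapsto\widehat{v^m}(k)$ therefore gives
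\[
\sum_{j=1}^n\bigl|\widehat{v_j^m}(k)\bigr|^2\le\frac1{1+m^2}\quad\text{for every }k\in\Z .
\]
Together with Lemma \ref{L4.3} this yields
\[
\sum_{j=1}^n\int_3^4|v_j^m|^2dr\le16\Bigl(\frac2{1+m^2}+\frac1{\sqrt\mu}\Bigr).
\]
The sum of the right hand side over $|m|\le\frac12\sqrt\mu$ is bounded independently of $\mu$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P4}]
By \eqref{E4.2} and the min-max principle, the ordered eigenvalues of $-\Delta_\e$ and of $A_\e$ differ by a uniformly bounded amount. After enlarging $w$ we may therefore count the eigenvalues of $A_\e$.

Near $[0,\e_0]$ the $A_\e$ form a self-adjoint analytic family with constant domain and compact resolvent. By Rellich's theorem \cite[Chapter VII, Theorem 3.9]{Ka} there are eigenvalues $\mu_j(\e)$ and an orthonormal basis of corresponding eigenfunctions $v_j(\e)$, $j\ge1$, all analytic in $\e\in[0,\e_0]$. We differentiate the identities $\langle v_j,v_l\rangle=\delta_{jl}$ and $\langle A_\e v_j,v_l\rangle=\mu_j\delta_{jl}$. By \eqref{E4.1} this gives
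\begin{equation}\label{E4.5}
Q(v_j,v_l)+(\mu_l-\mu_j)\langle\partial_\e v_j,v_l\rangle=\mu_j'\,\delta_{jl}.
\end{equation}
In particular $\mu_j'=Q(v_j)\ge1$.

Fix $\mu\ge\mu_0$. Let $\mathcal J(\mu)$ be the set of all $j$ for which $\mu_j(\e_j)=\mu$ for some, necessarily unique, $\e_j\in[0,\e_0]$. For these $j$ we have $\mu_j(0)\le\mu$. So $\#\mathcal J(\mu)\le C\mu$ by Weyl's law for $g_0$.

The functions $v_j(\e_j)$, $j\in\mathcal J(\mu)$, are pairwise $Q$-orthogonal. If $\e_j=\e_l$, this follows from \eqref{E4.5}. If $\e_j\ne\e_l$, it follows from \eqref{E4.1}, which gives
\[
(\e_j-\e_l)\,Q\bigl(v_j(\e_j),v_l(\e_l)\bigr)
=\langle A_{\e_j}v_j(\e_j),v_l(\e_l)\rangle-\langle v_j(\e_j),A_{\e_l}v_l(\e_l)\rangle=0 .
\]
We normalize these functions with respect to $Q$ and apply Lemma \ref{L4.4}. The result is
\[
\sum_{j\in\mathcal J(\mu)}\frac1{\mu_j'(\e_j)}\le C ,
\]
with $C$ independent of $\mu$. For $E\ge\mu_0+w$ the substitutions $\mu=\mu_j(\e)$ now show that
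\[
\int_0^{\e_0}\#\{j\;|\;|\mu_j(\e)-E|\le w\}\,d\e
=\int_{E-w}^{E+w}\sum_{j\in\mathcal J(\mu)}\frac{d\mu}{\mu_j'(\e_j)}\le2Cw .\qedhere
\]
\end{proof}

Next we construct the approximate eigenfunctions. We fix $\e\in[0,\e_0]$, and norms now refer to the area of $g_\e$. Let $x_0\in M$ be a point with $r(x_0)=0$, and put
\[
\omega_k=\frac1{10}\Bigl(2\pi k+\frac\pi2\Bigr),\qquad k\in\N,\ k\ge2 .
\]

\begin{lemma}\label{L4.5}
There are $\sigma$-invariant functions $\psi_k\in C^\infty(M)$ and a constant $C$ such that, for all $k$,
\[
\|\psi_k\|\le C,\qquad\|(\Delta_\e+\omega_k^2)\psi_k\|\le C,\qquad\psi_k(x_0)=\omega_k^{1/2}.
\]
\end{lemma}

\begin{proof}
Write $\omega=\omega_k$. For a $\pi$-periodic function $a\in C^\infty(S^1)$ define
\begin{gather*}
F_a(r,\theta)=\sqrt\omega\int_0^{2\pi}a(\alpha)e^{i\omega r\cos(\alpha-\theta)}d\alpha,\\
U_a=\sqrt r\,F_a,\qquad V_a=\sqrt{8\pi}\,a(\theta)\cos(\omega r-\tfrac\pi4).
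\end{gather*}
As a superposition of plane waves, $F_a$ is a smooth solution of the Helmholtz equation on the Euclidean plane. Moreover $\partial_\theta^2U_a=U_{a''}$. Hence
\begin{equation}\label{E4.6}
(\partial_r^2+\omega^2)U_a=-r^{-2}\bigl(U_{a''}+\tfrac14U_a\bigr).
\end{equation}

Both $U_a$ and $V_a$ are functions of $\tau=\omega r$ and $\theta$. We apply the method of stationary phase to the integral and to its $\tau$-derivative; the critical points are $\alpha=\theta$ and $\alpha=\theta+\pi$. It shows that $U_a-V_a$ and $\partial_\tau(U_a-V_a)$ are $O(1/\tau)$ for $\tau\ge1$, uniformly in $\theta$. For $\tau\le1$ the function $U_a$ is obviously bounded. So, with $C$ depending only on $a$,
\begin{equation}\label{E4.7}
|U_a|\le C\ \text{ for }r>0,\qquad
\omega|U_a-V_a|+|\partial_r(U_a-V_a)|\le C\ \text{ for }2\le r\le3 .
\end{equation}

The Laplacian $\bar\Delta$ of $\bar g_\e$ satisfies
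\[
L:=f_\e^{1/2}(\bar\Delta+\omega^2)f_\e^{-1/2}=\partial_r^2+\omega^2+f_\e^{-2}\partial_\theta^2+B,
\qquad B=\frac{f_\e'^2}{4f_\e^2}-\frac{f_\e''}{2f_\e}.
\]
Near $0$ the function $f_\e$ extends to a smooth odd function with $f_\e'(0)=1$. Thus $f_\e^{-2}-r^{-2}$ and $B-\frac14r^{-2}$ are bounded on $(0,5]$. By \eqref{E4.6} and \eqref{E4.7},
\[
LU_a=(f_\e^{-2}-r^{-2})U_{a''}+(B-\tfrac14r^{-2})U_a
\]
is bounded on $\{0<r\le5\}$, uniformly in $k$. The same holds for $LV_a=(1+\e)V_{a''}$ on $\{2\le r\le8\}$.

Now choose $a$ even, $\pi$-periodic, supported in $\{\frac\pi4\le|\theta|\le\frac{3\pi}4\}$, and with integral $1$. Let $\beta(r)$ be smooth with $\beta=1$ for $r\le2$ and $\beta=0$ for $r\ge3$. Put
\[
Y=\beta U_a+(1-\beta)V_a\ \text{ for }r\le5,\qquad Y(10-r,\theta)=Y(r,\theta).
\]
Since $10\omega-\frac\pi2\in2\pi\Z$, the function $V_a$ is invariant under $r\mapsto10-r$. So $Y=V_a$ for $3\le r\le7$, and $Y$ is smooth. By \eqref{E4.7} the terms $2\beta'\partial_r(U_a-V_a)+\beta''(U_a-V_a)$ arising from the cutoff are uniformly bounded. Hence $Y$ and $LY$ are uniformly bounded.

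The function $\bar\psi=f_\e^{-1/2}Y$ equals $(r/f_\e)^{1/2}F_a$ near $r=0$. So it is smooth on $\Sigma$ and takes the value $\sqrt\omega$ at the poles. The area element of $\bar g_\e$ is $f_\e\,dr\,d\theta$. Therefore $\bar\psi$ and $(\bar\Delta+\omega^2)\bar\psi$ are bounded in $L^2(\Sigma)$, uniformly in $k$. Finally, $\bar\psi$ is even in $\theta$ and vanishes on the set \eqref{E2.1}, which contains the closure of $P(D)$. By Proposition \ref{P2}(i), $\psi_k=\bar\psi\circ P$ has the required properties.
\end{proof}

In the rest of this section $(\phi_j)$ is an arbitrary orthonormal basis of $g_\e$-eigenfunctions, with eigenvalues $\lambda_j^2$, either on $M$ or on $M/\sigma$. In the second case we replace $x_0$ and $\psi_k$ by the point and the functions they induce on $M/\sigma$.

\begin{lemma}\label{L4.6}
There exist $w\in\N$ and $c_1>0$, independent of the basis, such that for all large $k$
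\[
\sum_{|\lambda_j^2-\omega_k^2|\le w}|\phi_j(x_0)|^2\ge c_1\omega_k .
\]
\end{lemma}

\begin{proof}
Write $\omega=\omega_k$ and $\psi_k=\sum_ja_j\phi_j$. The series converges uniformly since $\psi_k$ is smooth. By Lemma \ref{L4.5},
\[
\sum_j|a_j|^2\le C,\qquad\sum_j(\lambda_j^2-\omega^2)^2|a_j|^2\le C .
\]
The Cauchy--Schwarz inequality gives
\begin{equation}\label{E4.8}
\Bigl|\sum_{|\lambda_j^2-\omega^2|>w}a_j\phi_j(x_0)\Bigr|^2
\le C\sum_{|\lambda_j^2-\omega^2|>w}\frac{|\phi_j(x_0)|^2}{(\lambda_j^2-\omega^2)^2}.
\end{equation}
We estimate the right hand side by \eqref{E1.1}. The terms with $|\lambda_j-\omega|\le1$ contribute at most $C\omega/w^2$. For an integer $l\ge1$, the terms with $l<|\lambda_j-\omega|\le l+1$ contribute at most
\[
\frac{C(\omega+l)}{l^2\max\{\omega,l\}^2}\le\frac{C}{l^2\omega}.
\]
So \eqref{E4.8} is at most $C(\omega/w^2+1/\omega)$, with $C$ independent of $w$ and $k$.

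Fix $w$ so large that this is less than $\omega/4$ for all large $k$. Since $\psi_k(x_0)=\sqrt\omega$, we obtain
\[
\frac{\omega}4\le\Bigl|\sum_{|\lambda_j^2-\omega^2|\le w}a_j\phi_j(x_0)\Bigr|^2\le C\sum_{|\lambda_j^2-\omega^2|\le w}|\phi_j(x_0)|^2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{P1}(ii)]
The numbers $\omega_k$ do not depend on $\e$. So Proposition \ref{P4} and Fatou's lemma show that almost every $\e\in[0,\e_0]$ satisfies
\begin{equation}\label{E4.9}
\liminf_{n\to\infty}\frac1n\sum_{n<k\le2n}N_\e(\omega_k^2,w)<\infty\quad\text{for all }w\in\N .
\end{equation}
Fix such an $\e$, and take $w$ and $c_1$ from Lemma \ref{L4.6}. By \eqref{E4.9} there is a number $N$ such that, for infinitely many $n$, at least half of the integers $k\in(n,2n]$ satisfy $N_\e(\omega_k^2,w)\le N$. The same bound holds for the eigenvalues of $M/\sigma$, since its eigenfunctions lift to $M$.

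For each such $k$, if it is large, Lemma \ref{L4.6} provides an index $j$ with
\[
|\lambda_j^2-\omega_k^2|\le w\qquad\text{and}\qquad|\phi_j(x_0)|^2\ge\frac{c_1}N\,\omega_k\ge\frac{c_1}{2N}\,\lambda_j .
\]
Different large $k$ give different $j$, because $\omega_{k+1}^2-\omega_k^2\to\infty$. Also $\lambda_j\le2n$ for large $n$. This proves \eqref{E1.2} with $c_0=(c_1/2N)^{1/2}$.
\end{proof}

\begin{remark}
The eigenfunctions in \eqref{E1.2} also attain Sogge's bounds $\|\phi_j\|_{L^p}\le C\lambda_j^{1/2-2/p}$, $6\le p\le\infty$, see \cite{So}. Indeed, elliptic estimates on balls of radius $1/\lambda_j$ give $\|\nabla\phi_j\|_\infty\le C\lambda_j^{3/2}$. So $|\phi_j|\ge\frac12c_0\lambda_j^{1/2}$ on a ball about $x_0$ with radius comparable to $1/\lambda_j$.
\end{remark}

\section{Historical remarks and open problems}\label{sec5}

Most work on maximal eigenfunction growth concerns necessary conditions. There must be a point at which the directions of geodesic loops have positive measure \cite{SZ1}, and this condition was refined in \cite{STZ} and \cite{CG}. It is not sufficient: \cite[Theorem 1.6]{SZ1} gives tori that satisfy it and have maximal remainder in the local Weyl law, but whose eigenfunctions do not grow maximally. A real analytic surface with maximal growth has a point through which all geodesics are closed \cite{SZ2}. On surfaces without conjugate points the sup-norm bound improves logarithmically \cite{Be}.

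Recently Chabert and Lefeuvre \cite{CL} showed that H\"ormander's bound is attained by \emph{magnetic} Laplacians on hyperbolic surfaces. This happens at energies where the magnetic flow is periodic. We know of no earlier Riemannian manifold with ergodic geodesic flow and maximal eigenfunction growth.

Section \ref{sec3} follows the method of Donnay \cite{Do} and of Burns and Gerber \cite{BG2}, who combine focusing caps with negative curvature. It is a simple variation on their examples to let a band of closed geodesics pass through the caps, and we claim no novelty for it.

The functions $\psi_k$ are analogues of the bouncing ball quasimodes of the stadium. Zelditch \cite{Ze1} observed that such quasimodes give information on eigenfunctions once the number of nearby eigenvalues is bounded. Hassell \cite{Ha} had the idea of obtaining such a bound for almost every member of a one-parameter family. In his proof that quantum unique ergodicity fails, a lower bound for the speed of all eigenvalues comes from the hypothesis to be refuted. No such bound is available here, and Lemma \ref{L4.4} takes its place.

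Proposition \ref{P4} is an estimate of Wegner type \cite{We}, and the $Q$-orthogonality in its proof is a form of spectral averaging, cf.\ \cite{CH}. Propagation estimates were combined with separation of variables on a flat piece by Burq and Zworski \cite{BZ}.

Our argument does not exhibit a single good value of $\e$.

\begin{question}
Does $g_\e$ have maximal eigenfunction growth for every $\e\in[0,\e_0]$?
\end{question}

In dimension $n$ an interval of fixed length near $E$ contains on average about $E^{(n-2)/2}$ eigenvalues. So Proposition \ref{P4} has no direct analogue for $n\ge3$, and we leave the following question open.

\begin{question}
Is there a closed Riemannian manifold of dimension $n\ge3$ with ergodic geodesic flow and $\limsup_{j\to\infty}\lambda_j^{-(n-1)/2}\|\phi_j\|_\infty>0$?
\end{question}

\appendix
\section{Proof of Proposition \ref{P2}}

On $D_j$ let $\rho=\sqrt{(r-5)^2+(\theta-\theta_j)^2}\in[0,\delta)$. There is a holomorphic coordinate $\zeta$ on $D_j$ with $\zeta^2=(r-5)+i(\theta-\theta_j)$. In this coordinate $\rho=|\zeta|^2$ and $P^*\bar g_0=4\rho\,|d\zeta|^2$.

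\begin{proof}[Proof of Proposition \ref{P2}] $ $\\
Step 1: The metric $g_0$.

Choose $\ell\in C^\infty([0,\infty))$ with $\ell(0)=\frac12$, $\ell'<0$ on $[0,\delta)$, and $\ell=0$ on $[\delta,\infty)$, such that $\ell(\rho)=\exp(-1/(\delta-\rho))$ for $\rho<\delta$ close to $\delta$. For these $\rho$ we have $\ell/|\ell'|=(\delta-\rho)^2$. Hence
\begin{equation}\label{EA.1}
\ell/|\ell'|\ \text{ is bounded on }[0,\delta).
\end{equation}
Put $\chi(\rho)=\int_\rho^\delta\ell(s)s^{-1}ds$ on $D$, and $\chi=0$ on $M\setminus D$. Define
\[
g_0=e^{2\chi}P^*\bar g_0 .
\]
Since $\ell(0)=\frac12$, the function $2\chi+\log\rho$ is smooth in $\rho$ up to $\rho=0$. So $g_0=4e^{2\chi+\log\rho}|d\zeta|^2$ extends to a smooth metric at the ramification points. On $D$ its curvature is
\begin{equation}\label{EA.2}
-e^{-2\chi}\,\frac{(\rho\chi')'}{\rho}=\ell'(\rho)\,e^{-2\chi-\log\rho}<0 .
\end{equation}

\noindent Step 2: The form $q$.

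Let $b=b(\rho)$ be smooth with values in $[0,1]$, with $b=1$ for $\rho\le\frac\delta4$ and $b=0$ for $\rho\ge\frac\delta2$. Extend it by zero to $M$, and set
\[
q(\xi)=b\,g_0^*(\xi)+(1-b)\,e^{-2\chi}\,\xi(\partial_\theta)^2 .
\]
This form is smooth and nonnegative. Both $g_0$ and $q$ are $\sigma$-invariant, and (i) follows from \eqref{E1.4}. At all points with $b=0$ we have
\begin{equation}\label{EA.3}
g_\e=e^{2\chi}P^*\bar g_\e .
\end{equation}

\noindent Step 3: Proof of (ii).

On the compact set $\{\rho\le\frac\delta2\}$ the curvature of $g_\e$ is negative for small $\e$, by \eqref{EA.2} and continuity. On $\{\frac\delta2<\rho<\delta\}$ we have $g_\e=e^{2\chi}(dr^2+(1+\e)^{-1}d\theta^2)$ by \eqref{EA.3}. This metric has curvature
\[
-e^{-2\chi}\bigl(\partial_r^2\chi+(1+\e)\partial_\theta^2\chi\bigr).
\]
The Hessian of $\chi$ with respect to $dr^2+d\theta^2$ has the eigenvalues $\chi''=|\ell'|/\rho+\ell/\rho^2$ and $\chi'/\rho=-\ell/\rho^2$. Therefore
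\[
\partial_r^2\chi+(1+\e)\partial_\theta^2\chi\ge\frac{|\ell'|}\rho-\e\,\frac{\ell}{\rho^2}.
\]
By \eqref{EA.1} the right hand side is positive on $(\frac\delta2,\delta)$ for all sufficiently small $\e\ge0$. We choose $\e_0\in(0,1]$ accordingly.

\medskip
\noindent Step 4: Proof of (iii).

The form $q$ is positive definite where $b>0$. So a geodesic $c$ as in (iii) stays in $\{b=0\}$ and is everywhere orthogonal to $\partial_\theta$. By \eqref{EA.3}, $P\circ c$ is a regular curve tangent to the meridians. Its $\bar g_\e$-speed is $e^{-\chi}$, which is bounded away from zero on the compact set $\{b=0\}$. Hence $P\circ c$ runs from pole to pole, and $c$ meets $Z$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BS} V. Bangert and S. Suhr, \emph{A Riemannian plane with only two injective geodesics}, arXiv preprint, August 2022.

\bibitem{Be} P. B\'erard, \emph{On the wave equation on a compact Riemannian manifold without conjugate points}, Math. Z. 155 (1977), 249--276.

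\bibitem{BG1} K. Burns and M. Gerber, \emph{Continuous invariant cone families and ergodicity of flows in dimension three}, Ergodic Theory Dynam. Systems 9 (1989), 19--25.

\bibitem{BG2} K. Burns and M. Gerber, \emph{Real analytic Bernoulli geodesic flows on $S^2$}, Ergodic Theory Dynam. Systems 9 (1989), 27--45.

\bibitem{BZ} N. Burq and M. Zworski, \emph{Bouncing ball modes and quantum chaos}, SIAM Rev. 47 (2005), 43--49.

\bibitem{CG} Y. Canzani and J. Galkowski, \emph{On the growth of eigenfunction averages: microlocalization and geometry}, Duke Math. J. 168 (2019), 2991--3055.

\bibitem{CL} A. Chabert and T. Lefeuvre, \emph{Zonal states and improved $L^\infty$ bounds for eigenfunctions of magnetic Laplacians on hyperbolic surfaces}, arXiv:2603.12177.

\bibitem{CH} J.-M. Combes and P. D. Hislop, \emph{Localization for some continuous, random Hamiltonians in $d$-dimensions}, J. Funct. Anal. 124 (1994), 149--180.

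\bibitem{Do} V. J. Donnay, \emph{Geodesic flow on the two-sphere}. Part I: Ergodic Theory Dynam. Systems 8 (1988), 531--553. Part II: Lecture Notes in Math. 1342, Springer, 1988, 112--153.

\bibitem{GS} H. Gluck and D. Singer, \emph{Scattering of geodesic fields, I}, Ann. of Math. 108 (1978), 347--372.

\bibitem{Ha} A. Hassell, \emph{Ergodic billiards that are not quantum unique ergodic}, with an appendix by A. Hassell and L. Hillairet, Ann. of Math. 171 (2010), 605--618.

\bibitem{Ho} L. H\"ormander, \emph{The spectral function of an elliptic operator}, Acta Math. 121 (1968), 193--218.

\bibitem{Ka} T. Kato, \emph{Perturbation theory for linear operators}, second edition, Springer, 1976.

\bibitem{KB} A. Katok and K. Burns, \emph{Infinitesimal Lyapunov functions, invariant cone families and stochastic properties of smooth dynamical systems}, Ergodic Theory Dynam. Systems 14 (1994), 757--785.

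\bibitem{So} C. D. Sogge, \emph{Concerning the $L^p$ norm of spectral clusters for second-order elliptic operators on compact manifolds}, J. Funct. Anal. 77 (1988), 123--138.

\bibitem{STZ} C. D. Sogge, J. A. Toth and S. Zelditch, \emph{About the blowup of quasimodes on Riemannian manifolds}, J. Geom. Anal. 21 (2011), 150--173.

\bibitem{SZ1} C. D. Sogge and S. Zelditch, \emph{Riemannian manifolds with maximal eigenfunction growth}, Duke Math. J. 114 (2002), 387--437; arXiv:math/0103172.

\bibitem{SZ2} C. D. Sogge and S. Zelditch, \emph{Focal points and sup-norms of eigenfunctions II: the two-dimensional case}, Rev. Mat. Iberoam. 32 (2016), 995--999.

\bibitem{We} F. Wegner, \emph{Bounds on the density of states in disordered systems}, Z. Phys. B 44 (1981), 9--15.

\bibitem{Ze1} S. Zelditch, \emph{Note on quantum unique ergodicity}, Proc. Amer. Math. Soc. 132 (2004), 1869--1872.

\bibitem{Ze2} S. Zelditch, \emph{Local and global analysis of eigenfunctions}, arXiv:0903.3420.

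\bibitem{Ze3} S. Zelditch, \emph{Park City lectures on eigenfunctions}, arXiv:1310.7888.

\bibitem{Zw} M. Zworski, \emph{Semiclassical analysis}, Graduate Studies in Mathematics 138, Amer. Math. Soc., 2012.

\end{thebibliography}

\end{document}
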